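\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{enumerate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Knotted projective planes of bridge number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract:}
A knot in $S^3$ with a single minimum is trivial. We show that this fails for projective planes in $S^4$: there are infinitely many smoothly distinct ones with a single minimum. Equivalently, the unknot bounds infinitely many ribbon M\"obius bands. Each of our projective planes can be positioned with one minimum, or with one maximum, but not with both. They answer a question of Joseph and Pongtanapaisan, by showing that the bridge trisection index of a surface can exceed the lower bound given by its number of minima. We build the examples from 2-bridge knots, remove all but one of their minima by handle calculus and Property R, and tell them apart with Miyazawa's real Seiberg--Witten degree.

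\section{Introduction}

The \textbf{bridge number} $\beta(S)$ of a smooth closed surface $S\subset S^4$ is the least number of minima that the standard height function has on a surface in Morse position isotopic to $S$. It is bounded below by the \textbf{meridional rank} $\mu(S)$, the least number of meridians generating $\pi_1(S^4\setminus S)$. Joseph and Pongtanapaisan \cite{JP} compared these two invariants, in analogy with the Meridional Rank Conjecture for classical knots, and found large families on which they agree.

The first thing one learns about the classical bridge number is that it equals one only for the unknot. For surfaces, the known unknotting theorems need control of the maxima as well. A sphere with four critical points is unknotted by a theorem of Scharlemann \cite{Sch}, and a projective plane with one minimum and one maximum is unknotted by a theorem of Bleiler and Scharlemann \cite{BS}. The following problem is raised, for spheres, in the introduction of \cite{JP}.

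\begin{quest}\label{q:one}
Is a surface with $\beta(S)=1$ unknotted?
\end{quest}

A second problem concerns the \textbf{bridge trisection index} $b(S)$ of Meier and Zupan \cite{MZ}. A bridge trisection contains three systems of disks, and any of them can serve as the set of minima. This gives $b(S)\geq 3\beta(S)-\chi(S)$, with equality exactly when the three systems can be minimized at the same time. Equality holds in every case computed in \cite{JP}.

\begin{quest}[{\cite[Section 6]{JP}}]\label{q:tri}
Can the inequality $b(S)\geq 3\beta(S)-\chi(S)$ be strict?
\end{quest}

We answer Question \ref{q:one} in the negative for projective planes, and deduce a positive answer to Question \ref{q:tri}. Write $P_\pm$ for the unknotted projective plane with normal Euler number $\pm2$, and $|\deg|$ for Miyazawa's invariant \cite{Miy}, which takes the value $1$ on $P_+$.

\begin{restatable}{thm}{mainthm}\label{thm:main}
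For every odd $q\geq 3$ there is a projective plane $P_q\subset S^4$ of normal Euler number $2$ with
\[\beta(P_q)=\mu(P_q)=1\qquad\text{and}\qquad |\deg(P_q)|=q.\]
The surfaces $P_q$ are topologically isotopic to $P_+$, but no two of $P_+,P_3,P_5,\dots$ are related by a diffeomorphism of $S^4$.
\end{restatable}

Thus the hypothesis on maxima in the Bleiler--Scharlemann theorem cannot be dropped. Recall that a surface in $B^4$ is \textbf{ribbon} if, after an isotopy, the radius function has no interior maxima on it.

\begin{restatable}{cor}{ribboncor}\label{cor:ribbon}
The unknot bounds infinitely many pairwise inequivalent ribbon M\"obius bands in $B^4$. Each $P_q$ has a Morse position with one minimum and a Morse position with one maximum, but none with both.
\end{restatable}

\begin{restatable}{thm}{trithm}\label{thm:tri}
There are infinitely many projective planes, and infinitely many Klein bottles, with $b(S)>3\beta(S)-\chi(S)$. Among disconnected surfaces the difference is unbounded.
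\end{restatable}

Exotic nonorientable surfaces in $S^4$ go back to Finashin, Kreck and Viro \cite{FKV}. The first exotic projective planes are Miyazawa's \cite{Miy}; see also \cite{HKM,Kuh}. They are connected sums of $P_+$ with roll-spun knots, and their descriptions have at least three minima. We do not know their bridge numbers. The difficulty in Theorem \ref{thm:main} is therefore the upper bound on $\beta$. Summing with $P_+$ gives the meridian order two and can make the group collapse, but this does not in itself cancel any critical points.

Our examples are also connected sums $K\# P_+$. The sphere $K$ is made from a 2-bridge knot $J$ by gluing along 3-tori, in the manner of Plotnick \cite{Plo} and Fintushel--Stern \cite{FS}. It is designed so that the 2-handle which $P_+$ adds to the exterior cancels a 1-handle geometrically. That an unknotted projective plane can absorb knotting was first seen by Viro \cite{Vir}. After the cancellation, one must still show that the remaining handles of $S^4$ are standard. This is an instance of the Generalized Property R problem, and our gluing is chosen so that it can be solved by the mechanism that unknots Zeeman's 1-twist spins \cite{Zee}. When $J$ is a torus knot, we compute the degree by reducing to results of Miyazawa \cite{Miy}, Miyazawa--Park--Taniguchi \cite{MPT} and Li \cite{Li}.

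Since our surfaces satisfy $\mu=\beta$, they do not decide the Meridional Rank Conjecture for surfaces. We also leave Question \ref{q:one} open for spheres. There the same invariant cannot help, as the next statement shows.

\begin{restatable}{prop}{sphereprop}\label{prop:sphere}
If $K\subset S^4$ is a 2-knot with $\beta(K)=1$, then $|\deg(K)|=1$.
\end{restatable}

\subsection*{Organization}
Section \ref{sec:prelims} collects the results that we quote. Section \ref{sec:criterion} gives a condition on a handle decomposition of the exterior which forces $\beta=1$. In Section \ref{sec:construction} we construct a projective plane from each 2-bridge knot and check this condition. In Section \ref{sec:degree} we compute the degree and prove Theorem \ref{thm:main}, Corollary \ref{cor:ribbon} and Proposition \ref{prop:sphere}. Theorem \ref{thm:tri} is proved in Section \ref{sec:trisections}.

\section{Preliminaries}\label{sec:prelims}

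Everything is smooth unless we say otherwise, and $\nu$ denotes a tubular neighborhood. We use the same letter for a 2-handle and its attaching circle.

\subsection{Summing with an unknotted projective plane}
A \textbf{framed meridian} of a surface $F$ is a fiber of the circle bundle $\partial\nu F\to F$, framed by the nearby fibers.

\begin{lem}\label{lem:crosscap}
Let $K$ be a sphere with trivial normal bundle in a closed oriented 4-manifold. Let $X_K$ be its exterior, and write $\partial X_K=S^1\times S^2$ so that the circles $S^1\times\{pt\}$ are the meridians. Let $\gamma\subset S^2$ be a circle, let $z\in S^2\setminus\gamma$, and let $h\subset S^1\times\gamma$ be a simple closed curve running twice around $S^1$ and once around $\gamma$. Then, for one choice of sign, the exterior of $K\# P_\pm$ is obtained from $X_K$ by attaching a 2-handle along $h$ with some framing, and $S^1\times\{z\}$ with the product framing is a framed meridian of $K\#P_\pm$.
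\end{lem}

\begin{proof}
Remove a small ball meeting $K$ in a trivial disk. This does not change the exterior. Draw the unknot $O$ on the boundary as the closure of a 2-braid with one crossing. A band between the two strands turns $O$ into another unknot, and capping that off produces $K\#P_\pm$, with sign determined by the crossing. The band adds to the exterior a 2-handle along the braid axis, and the cap adds nothing \cite[Section 6.2]{GS}. The axis and $O$ form a $(2,\pm4)$ torus link. So the axis lies on a torus parallel to $\partial\nu O$, where it runs twice along the meridian and once along the longitude. The two signs of the crossing give the two such curves.
\end{proof}

\subsection{Surgeries giving $\#^n S^1\times S^2$}
We need the following consequence of Gabai's work on Property R \cite{Gab}.

\begin{thm}[{\cite[Proposition 3.2]{GST}}]\label{thm:2R}
Suppose that integral surgery on a 2-component link in $S^3$ gives $\#^2S^1\times S^2$, and that one component is unknotted. Then handle slides turn the link into a $0$-framed unlink.
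\end{thm}

We also use the theorem of Laudenbach and Po\'enaru \cite{LP} that every diffeomorphism of $\#^nS^1\times S^2$ extends over $\natural^nS^1\times B^3$.

\subsection{The real Seiberg--Witten degree}\label{sec:degfacts}
Let $\widetilde X$ be a closed oriented 4-manifold with an involution $\iota$ and a real spin$^c$ structure. Suppose that the $(-1)$-eigenspaces of $\iota^*$ on $H^1(\widetilde X;\R)$ and $H^+(\widetilde X)$ vanish, and that the Dirac operator has index zero. The real Bauer--Furuta invariant is then a stable map between spheres of equal dimension, and $|\deg|$ is the absolute value of its degree \cite{Miy,Bar}. A \textbf{real spin structure} is a spin structure on which $\iota$ has a lift of order four; it determines a real spin$^c$ structure.

Applied to double branched covers, this gives diffeomorphism invariants $|\deg(K)|$ of 2-knots, and $|\deg(P)|$ of projective planes whose double branched cover is an integral homology $\overline{\mathbb{CP}}^2$. We use these facts.

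\begin{enumerate}[(D1)]
\item The degree of 2-knots is multiplicative under connected sum. We have $|\deg(P_+)|=1$, and $|\deg(K\#P_+)|=|\deg(K)|$ whenever the double branched cover of $K$ is an integral homology sphere \cite[Theorems 1.8 and 1.9]{Miy}.

\item The double cover of a homology $S^1\times S^3$ has a unique real spin$^c$ structure, up to isomorphism and sign. If the manifold is obtained from $S^4$ by surgery on a 2-knot $K$, its degree is $|\deg(K)|$ \cite[Lemma 7.1 and Proposition 7.3]{MPT}.

\item Let $k\subset S^3$ be a knot of determinant one. The degree of its 1-roll spin equals a three-dimensional invariant $|\deg(k)|$ \cite[Section 4]{Miy}, and $|\deg(k)|=|\Delta_k(i)|$, where $\Delta_k$ is the Alexander polynomial and $i=\sqrt{-1}$ \cite{Li}.

\item If $\iota$ preserves a metric of positive scalar curvature, then every real spin structure has $|\deg|=1$ \cite[Proposition 1.3]{Bar}.

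\item Suppose that $\widetilde X=\widetilde X_0\cup_{\widetilde Y}\widetilde X_1$, where all four spaces are connected and invariant and have no anti-invariant first real cohomology. Then $\widetilde X_0$ and $\widetilde X_1$ have relative invariants in the stable homotopy groups of the real Floer homotopy types of $\pm\widetilde Y$, and the invariant of $\widetilde X$ is their Spanier--Whitehead pairing \cite[Theorem 2.12]{Miy}.
\end{enumerate}

Surgery on the 1-roll spin of $k$ gives the manifold obtained from $S^1\times(S^3\setminus\nu k)$ by gluing in $T^2\times D^2$, so that $\partial D^2$ is the sum of the $S^1$ factor and the Seifert longitude \cite{Lit,Plo}.

\section{A Criterion for Bridge Number One}\label{sec:criterion}

If $\beta(F)=1$, the exterior of $F$ has a handle decomposition with a single 1-handle. Here is a partial converse. Similar arguments are used to recognize ribbon disks in \cite{GST,AT,MiZ}.

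\begin{prop}\label{prop:criterion}
Let $F$ be a closed connected surface in a closed oriented 4-manifold $\Sigma$. Suppose that its exterior $X$ is obtained from $X_1\cong S^1\times B^3$ by attaching 2-handles along a framed link $L$, and then 3-handles. Let $m$ be a framed meridian of $F$ that lies in $\partial X_1$, away from these handles. Assume that:
\begin{enumerate}
\item $m$ meets a sphere $\{pt\}\times S^2\subset\partial X_1$ transversely in one point, so that attaching a 2-handle to $X_1$ along $m$ gives a 4-ball $C$;
\item in $\partial C=S^3$, handle slides turn $L$ into a $0$-framed unlink.
\end{enumerate}
Then $\Sigma\cong S^4$ and $\beta(F)=1$.
\end{prop}

\begin{proof}
Write $F=D\cup F^\circ$, where $D$ is a small disk about the point below $m$. The part of $\nu F$ over $D$ is a 2-handle attached to $X$ along $m$, with cocore $D$. So $C$ is embedded in $\Sigma$ and $C\cap F=D$. By (1) and the light bulb trick, $m$ is isotopic to $S^1\times\{pt\}$ in $\partial X_1$, and so $(C,D)$ is the standard ball pair.

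The rest of $\Sigma$ has two parts. The first is $\partial C\times I$ with the 2-handles $L$ attached, and it meets $F$ in $\partial D\times I$. The second, which we call $V$, consists of $\nu F^\circ$ and the 3-handles of $X$. Seen from $\nu F^\circ$ these are 1-handles, so $V\cong\natural^nS^1\times B^3$. The bands for the slides in (2) can be chosen to miss $\partial D$. We may therefore assume that $L$ is a $0$-framed unlink, which may link $\partial D$ in any way.

Since $F^\circ$ retracts to a graph, its normal circle bundle has a section. Pushing along the section isotopes $F^\circ$, rel boundary, into $\partial\nu F^\circ$. A further isotopy moves it off the feet of the 1-handles, to a surface $F'\subset\partial V$. Now $\partial V$ is the result of surgery on $L$, and after an isotopy $F'$ meets the surgery solid tori in meridian disks. These disks are parallel to the cores of the 2-handles. Deleting them from $F'$ leaves a connected surface $F''\subset S^3$, bounded by $\partial D$ and some parallel copies of components of $L$.

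By \cite{LP}, there is a diffeomorphism from $\Sigma\setminus\operatorname{int}C$ to $B^4$ that takes the cores of the 2-handles to the standard disks bounded by the unlink. Thus $\Sigma\cong S^4$, and $F$ consists of a standard disk in the lower hemisphere, the surface $F''$ in the equator, and some standard disks in the upper hemisphere. If there are no upper disks, push a small disk of $F''$ upward to make one. As $F''$ is connected, it carries a Morse function to $[0,1]$ that is $0$ on $\partial D$, is $1$ on the rest of the boundary, and has only saddles. Replacing $F''$ by the graph of this function gives a position of $F$ whose only minimum lies in $D$.
\end{proof}

\section{Projective Planes from 2-Bridge Knots}\label{sec:construction}

\subsection{The construction}
Let $J\subset S^3$ be a 2-bridge knot with exterior $E$, meridian $\mu$ and Seifert longitude $\lambda$. From here on, $\mu$ without an argument denotes this class. Let $H$ be the exterior of the two lower arcs in the lower ball. Then $E$ is obtained from the handlebody $H$ by attaching a 2-handle along the curve $r$ on the bridge sphere that bounds a disk between the upper arcs. Let $A_1,A_2\subset\partial H\cap\partial E$ be the annuli around the lower arcs, and let $D_1,D_2\subset H$ be bridge disks for these arcs. The disks cut $H$ into a ball.

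Choose coordinates $(u,x)\in(\R/\Z)^2$ on $\partial E$, in which the $u$-circles represent $\mu$ and the $x$-circles represent $\lambda$, so that:
\begin{itemize}
\item $A_1=\{|x|\leq\frac18\}$ and $A_2=\{|x-\frac12|\leq\frac18\}$;
\item $\partial D_j$ meets $A_j$ in the arc $u=\frac12$;
\item the longitude $\{u=0\}$ misses the 2-handle $r$.
\end{itemize}

\subsubsection{The first piece}
Let $Q=S^1\times E$. Write $y\in\R/\Z$ for the coordinate on the circle and $s$ for its homology class. Fix a degree one map $\varphi\colon\R/\Z\to\R/\Z$ that is $0$ outside $[\frac18,\frac15]$, and put $v=u-\varphi(y)$. This identifies
\[\partial Q=S^1_v\times T,\]
where $T$ is the torus with coordinates $(x,y)$. The $v$-circles represent $\mu$. We identify $T$ with $\{0\}\times T$. Its $x$-circles represent $\lambda$, and the curve $g=\{x=0\}\subset T$ represents
\[g=s+\mu.\]

\subsubsection{The second piece}
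Fix small numbers $\varepsilon>0$ and $\eta\neq0$. Let $p_\pm=(\pm\varepsilon,0)\in T$, and let $\delta$ be the short segment between these points. It crosses $g$ once. Let $\alpha$ be the arc that starts at $(0,\eta)\in g$, runs along $y=\eta$ in the negative $x$-direction almost all the way around $T$ to $(2\varepsilon,\eta)$, and then goes straight to $p_+$. Let $c$ be the curve obtained from $g$ by pushing a thin finger along $\alpha$ and just past $p_+$. Note that $c$ is isotopic to $g$ by an isotopy supported near $\alpha$, and hence away from $p_-$.

Let $W$ be the 3-manifold obtained from $T\times[0,1]$ by drilling out a pushed-in copy of $\delta\times\{1\}$ and attaching a 2-handle along $c\times\{1\}$. Its boundary consists of $T=T\times\{0\}$ and a second torus $T'$.

The data $(T,c,p_+,p_-)$ are a doubly pointed diagram of a knot in the solid torus with meridian $g$, and $W$ is the exterior of this knot. The knot is the union of $\delta$ with an arc from $p_+$ to $p_-$ that misses $c$. That arc follows $\alpha$ backward, crosses over $\delta$ once, and goes around $T$ a second time in the $x$-direction. So the knot is a closed 2-braid with one crossing, and $W$ is a cable space. Changing the sign of $\eta$ changes the crossing. We choose it so that the regular fiber of $W$ represents
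\[f=2\lambda+g\]
on $T$. Let $m$ and $m'$ be small concentric circles about $p_-$ on $T'$, with $m$ inside $m'$. They are meridians of the knot. Write $w$ for their class, oriented so that $g=2w$ in $H_1(W)$.

\begin{con}\label{con:main}
Let
\[N=Q\cup_{S^1_v\times T}(S^1_v\times W),\qquad \partial N=S^1_v\times T'.\]
Let $\sigma$ be a simple closed curve on the torus $S^1_v\times m'$ in the class
\[\sigma=\mu+2w.\]
Form $X_K$ from $N$ by attaching (solid torus)$\,\times I$ along a neighborhood of this torus, so that $\sigma$ bounds a disk. This amounts to attaching a 2-handle along $\sigma$ and a 3-handle.

Fiber $T'$ by circles, two of which are $m$ and $m'$. This fibers $\partial N$ by circles in the class $w$. Since $w$ and $\sigma$ meet once on $S^1_v\times m'$, the fibration induces a product structure $\partial X_K=S^1\times S^2$ in which $m=\{0\}\times m$ is a fiber. Define
\[\Sigma=X_K\cup(D^2\times S^2),\qquad K=\{0\}\times S^2,\qquad M=X_K\cup(S^1\times B^3).\]
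Thus $M$ is the result of surgery on $K$. It is also the result of gluing $T^2\times D^2$ to $N$ so that $\sigma=\partial D^2$.

Finally let $p=(\frac12,-\eta)$, regarded as a point of $T'$, and let $h=S^1_v\times\{p\}$. This curve lies on a torus parallel to $S^1_v\times m'$ and disjoint from $m$, and it represents $\mu=\sigma-2w$ there. So Lemma \ref{lem:crosscap} applies to $h$ and $m$. Orient $\Sigma$ so that the sign in that lemma is positive, and put
\[P(J)=K\# P_+\subset\Sigma.\]
\end{con}

The group $H_1(N)$ is free on $\mu$ and $w$, with $\lambda=0$ and $g=2w$. Hence $H_1(M)\cong\Z$ is generated by $w$. Since $M$ has Euler characteristic zero, it is a homology $S^1\times S^3$.

\begin{thm}\label{thm:onemin}
For every 2-bridge knot $J$, the manifold $\Sigma$ is diffeomorphic to $S^4$ and $\beta(P(J))=1$.
\end{thm}

By Proposition \ref{prop:criterion}, the theorem follows from Lemmas \ref{lem:cancel} and \ref{lem:link} below. Neither lemma depends on the framings of $\sigma$ and $h$.

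\subsection{A handle decomposition of the exterior}
Split the circle factor of $Q$ into $I_-=[-\frac14,\frac14]$ and the complementary arc $I_+$. The product handle decomposition of $Q$ has one 0-handle and the following further handles:
\begin{itemize}
\item 1-handles $a_1,a_2$ with cocores $I_-\times D_j$, and a 1-handle $a_s$, which is $I_+$ times the 0-handle of $H$;
\item 2-handles $e_j=I_+\times\nu D_j$ for $j=1,2$, and the product of $I_-$ with the 2-handle of $E$, which we again call $r$;
\item one 3-handle, the product of $I_+$ with the 2-handle of $E$.
\end{itemize}
Let $Q_1$ be the union of the 0-handle and the 1-handles. Let $\Delta\subset T$ be a small disk containing $\delta$, $m$ and $m'$. By our choice of coordinates, the following subsets of $\partial Q$ lie in $\partial Q_1$ and miss the handles of index at least two:
\begin{equation}\label{eq:visible}
\{0\}\times(g\cup\alpha),\qquad S^1_v\times\Delta\subset I_-\times A_1,\qquad h\subset I_-\times A_2. \tag{$*$}
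\end{equation}
Indeed, $\alpha$ lies in $I_-\times\{u=0\}$, while $g$ lies in $S^1\times A_1$ and has $u=0$ over $I_+$.

Drilling out $\delta$ is the same as attaching a 3-dimensional 1-handle to $\Delta$, and each of $m,m'$ runs over this handle once. Split $S^1_v$ into a short arc about $0$ and a long arc. Then $N$ is obtained from $Q$ by attaching:
\begin{itemize}
\item a 1-handle $a_w$ and a 2-handle $e_w$, the products of the short and long arcs with the 3-dimensional 1-handle;
\item a 2-handle $c$ and a 3-handle, the products of the short and long arcs with the 2-handle of $W$.
\end{itemize}
Isotope $\sigma$ in $S^1_v\times m'$ so that it winds around $m'$ only over the short arc, and misses $e_w$. The exterior $X$ of $P(J)$ is obtained from $N$ by attaching the 2-handles $\sigma$ and $h$ and one more 3-handle.

By \eqref{eq:visible}, all the 2-handles are attached directly to the union of the 0-handle and the 1-handles. So $X$ has one 0-handle, four 1-handles $a_1,a_2,a_s,a_w$, seven 2-handles
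\[c,\ h,\ \sigma,\qquad e_w,\ e_1,\ e_2,\ r,\]
and three 3-handles. The framed meridian $m$ misses the handles of index at least two. Let $X_1$ be the union of the 0-handle, the 1-handles, and $c,h,\sigma$. Let
\[L=e_w\cup e_1\cup e_2\cup r.\]

\begin{lem}\label{lem:cancel}
We have $X_1\cong S^1\times B^3$, and $m$ meets $\{pt\}\times S^2$ once.
\end{lem}

\begin{proof}
The curve $c$ runs once over $a_s$, while $h,\sigma,m$ miss $a_s$. So we can erase $a_s$ and $c$ without changing the other three curves. Next, $h$ runs once over $a_2$, while $\sigma$ and $m$ miss it. Erase this pair. Then $\sigma$ runs once over $a_1$, while $m$ misses it. Erase this pair too. What remains is the 1-handle $a_w$, with $m$ running over it once.
\end{proof}

\subsection{Trivializing the remaining link}
Let $C$ be the 4-ball obtained by attaching a 2-handle to $X_1$ along $m$. The complement in $\Sigma$ of $C$ and the 2-handles $L$ is made of three 3-handles and a disk bundle over a M\"obius band, so it is $\natural^4S^1\times B^3$. Hence surgery on $L\subset\partial C$ gives $\#^4S^1\times S^2$.

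\begin{lem}\label{lem:link}
Handle slides turn $L\subset\partial C$ into a $0$-framed unlink.
\end{lem}

\begin{proof}
We use the following remark twice. Suppose that, after attaching one component of $L$, we can attach a 3-handle along a sphere that crosses its belt circle once and misses the other components. Then that component is a split $0$-framed unknot, and attaching the pair changes neither $C$ nor the rest of the link. These 3-handles are auxiliary and need not be embedded in $\Sigma$.

\medskip
\noindent\textbf{Step 1: the component $e_w$.}
The framing of $m$ is given by the $v$-direction. So the 2-handle $m$ is the product of the short arc of $S^1_v$ with a 3-dimensional 2-handle attached along $m\subset T'$. Attach the product of the long arc with this same handle. It is a 3-handle that runs once over $e_w$ and misses $c,h,\sigma,e_1,e_2,r$. Thus $e_w$ is a split $0$-framed unknot.

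The 3-dimensional 2-handle refills the arc that we drilled out. Therefore $C$ is now identified with $Q_1\cup c\cup h\cup\sigma$, where the three attaching circles are the original curves in $S^1_v\times T$. The curve $\sigma$ runs once along $S^1_v$ on the boundary of the solid torus $S^1_v\times(\text{disk bounded by }m')$. Isotope it to the core $S^1_v\times\{p_-\}$. Then retract the finger of $c$, which turns $c$ into $g$, framed by the $v$-direction. The finger misses $\sigma$ and $h$. By \eqref{eq:visible}, neither isotopy meets $e_1$, $e_2$ or $r$.

\medskip
\noindent\textbf{Step 2: the component $e_1$.}
The torus $S^1_v\times g$ is the product of the circle factor of $Q$ with the core $\{x=0\}$ of $A_1$. It runs once over $e_1$ and misses $h,\sigma,e_2,r$. Compressing it by the 2-handle along $g$ gives a sphere, along which we attach a 3-handle. Thus $e_1$ is a split $0$-framed unknot as well.

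It follows that surgery on $e_2\cup r$ gives $\#^2S^1\times S^2$. By Theorem \ref{thm:2R}, it remains to show that $r$ becomes unknotted after slides over $e_2$.

\medskip
\noindent\textbf{Step 3: straightening $r$.}
We have $Q_1\cup e_1\cup e_2=S^1\times H$. The 2-handle along $g$ and the 3-handle of Step 2 together form (solid torus)$\,\times I$, attached along $S^1_v\times g$ with meridian $g=s+\mu$. This meridian meets $s$ once, so the circle fibration of $S^1\times H$ extends. We obtain a principal circle bundle $\mathcal T$ over the solid torus $H'$ formed by attaching a 2-handle to $H$ along the core of $A_1$. With the identifications of Steps 1 and 2,
\[C\cup e_2=\mathcal T\cup\sigma\cup h.\]
The relevant objects sit in $\mathcal T$ as follows.
\begin{itemize}
\item The cocore of $e_2$ is a section over $D_2$, which is a meridian disk of $H'$.
\item The curve $h$ is a section over the core $\ell$ of $A_2$, and $\ell$ meets $\partial D_2$ once.
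\item The curve $\sigma$ is a section over the circle $\{x=-\varepsilon\}$, which bounds a disk in $\partial H'$ missing $D_2$, $\ell$ and $r$. The solid torus above this disk has meridian $g$, and $\sigma$ represents $\mu$, which meets $g$ once. So we can isotope $\sigma$ inside this solid torus to the fiber over a point $z$.
\item The curve $r$ is a section over a curve in $\partial H'$ that is disjoint from $\ell$. On the bridge sphere this curve separates the two ends of each lower arc, because $J$ is a knot. Hence it is parallel to $\ell$, and $[r]=\pm[\sigma]\pm[h]$ in $H_1(\mathcal T)$.
\end{itemize}
Write $H'=S^1\times D^2$ so that $D_2=\{pt\}\times D^2$ and $\ell=S^1\times\{pt\}$. As $H'$ deformation retracts to $D_2\cup\ell$, we can trivialize the bundle so that the sections over $D_2$ and $\ell$ are both constant. Then $\mathcal T=T^2\times D^2$, and the cocore of $e_2$ is $\{pt\}\times D^2$. The curves $\sigma$ and $h$ are the two coordinate circles of $T^2$, lying on two different pages $T^2\times\{\theta\}$ of $\partial\mathcal T$.

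One of the two annuli in $\partial H'$ between $\ell$ and the projection of $r$ misses $z$. Isotope $r$ across it to a third page, close to that of $h$. Then isotope $r$ within this page to a straight curve missing the belt circle of $e_2$. The whole isotopy misses $\sigma$ and $h$. In $\partial C$ it is therefore a sequence of isotopies and slides of $r$ over $e_2$.

\medskip
\noindent\textbf{Step 4: $r$ is unknotted.}
Let $T_0$ be the punctured torus, so that $C=(T_0\times D^2)\cup\sigma\cup h$. The projection of $r$ to $T_0$ is a smoothing of the projections of $\sigma$ and $h$ at their single crossing. Choose an interval $I$ of pages in which $\sigma,r,h$ appear in this order. In $T_0\times I$, the curve $r$ is isotopic to a band sum of pushoffs $\sigma'$ and $h'$ of $\sigma$ and $h$, along the vertical arc above the crossing.

The handlebody $T_0\times I$ is a regular neighborhood of the union of $\sigma$, $h$ and this vertical arc, and $\partial(T_0\times D^2)$ is its double. Doubling the disk dual to the arc gives a sphere which meets $r$ twice. It splits $\partial(T_0\times D^2)$ into two summands $S^1\times S^2$, with $\sigma$ and $h$ as their standard cores $S^1\times\{pt\}$. After surgery on $\sigma$ and $h$, the knot $r$ is thus the connected sum of the knots $\sigma'$ and $h'$ in two copies of $S^3$.

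The complement of $\nu\sigma$ in its summand is a solid torus, and $\sigma'$ is isotopic to its core. After the surgery this solid torus is half of a genus one Heegaard splitting of $S^3$. So $\sigma'$ is unknotted. The same holds for $h'$, and hence for $r$.
\end{proof}

\begin{rem}
The choice $g=s+\mu$ is the 1-twist spin of $J$, and Step 3 is a form of Zeeman's unknotting \cite{Zee}. The isotopies in the proof pass across the 2-handle $m$, and therefore across the surface. They simplify the handles of the ambient sphere without unknotting $P(J)$.
\end{rem}

\section{Computing the Degree}\label{sec:degree}

\subsection{Regluing along tori}

\begin{defn}
A \textbf{decoration} of a compact connected oriented manifold $Z$ is a spin structure together with a surjection $\psi\colon H_1(Z)\to\{\pm1,\pm i\}$. We call it \textbf{acyclic} if the real homology of $Z$ twisted by $\psi^2$ vanishes.
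\end{defn}

The character $\psi^2$ defines a double cover $\widetilde Z$ with deck transformation $\iota$. On $\pi_1(\widetilde Z)$ the character $\psi$ takes values $\pm1$, and we use it to twist the pulled back spin structure. A generating deck transformation of the fourfold cover induces a lift of $\iota$ of order four. So a decoration gives a real spin structure on $\widetilde Z$.

If $Z$ is a closed 4-manifold with an acyclic decoration, then $Z$ and $\widetilde Z$ have the same signature, which must be zero. Hence the degree is defined, and we denote it by $|\deg(Z)|$. Every decoration of a homology $S^1\times S^3$ is acyclic, since its double cover is a rational homology $S^1\times S^3$, and it gives the degree in (D2).

The next lemma is a cut-and-paste argument of the kind used in \cite{Miy,MPT}.

\begin{lem}\label{lem:reglue}
Let $Z$ and $Z'$ be closed decorated 4-manifolds, each obtained by gluing $T^2\times D^2$ to the same manifold $Z_0$. Suppose that the decorations agree on $Z_0$, that $\psi$ is surjective on $H_1(\partial Z_0)$, and that $Z$ is acyclic. Then $Z'$ is acyclic and $|\deg(Z')|=|\deg(Z)|$.
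\end{lem}

\begin{proof}
The character $\psi^2$ is nontrivial on $\partial Z_0=T^3$ and on both copies of $T^2\times D^2$. So these are acyclic and have connected double covers. By the Mayer--Vietoris sequence $Z_0$ and $Z'$ are acyclic, and (D5) applies to both $Z$ and $Z'$.

Give $\partial Z_0$ a flat metric. Its double cover is a flat torus on which $\iota$ acts by a translation. By the Weitzenb\"ock formula all solutions of the three-dimensional Seiberg--Witten equations are reducible. There is no anti-invariant first cohomology, so the real Coulomb slice contains exactly one solution. The spin structure is not the translation-invariant one, since there $\iota$ lifts to an involution. Hence there are no harmonic spinors, and the solution is nondegenerate. All trajectories of finite energy are then constant, and the real Floer homotopy type is a sphere, just as for a metric of positive scalar curvature \cite[Section 10]{Man}.

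The relative invariants in (D5) are therefore elements of the stable homotopy groups of spheres, and up to sign the pairing is their product. The double of a decorated $T^2\times D^2$ is $T^2\times S^2$, which has $|\deg|=1$ by (D4). So the relative invariant of $T^2\times D^2$ is a unit. Both $|\deg(Z)|$ and $|\deg(Z')|$ are thus the absolute value of the relative invariant of $Z_0$.
\end{proof}

To apply the lemma we must know when spin structures extend. A spin structure on $T^2$ or $T^3$ differs from the translation-invariant one by a homomorphism $\omega\colon H_1\to\Z/2$. It extends over a filling by $S^1\times D^2$ or $T^2\times D^2$ exactly when $\omega(\partial D^2)\neq0$. If $T^2$ bounds a spin 3-manifold, then $\omega$ is nonzero on any slope that bounds an orientable surface.

\subsection{The case of torus knots}
Now let $J$ be the torus knot $T(2,q)$, with $q\geq3$ odd. We take the chirality for which the regular fiber of $E$ represents $\lambda+2q\mu$.

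\begin{lem}\label{lem:product}
We have $N\cong S^1\times Y$, where $Y$ is a 3-manifold with torus boundary and the following properties.
\begin{enumerate}
\item The images of $\mu$ and $w$ form a basis of $H_1(\partial Y)$. There is an isomorphism $H_1(Y)\cong\Z$ with $\mu\mapsto2$ and $w\mapsto1-4q$.
\item Filling $Y$ along $w$ gives a lens space of order $4q-1$.
\item The Alexander polynomial of $Y$ is $\Delta_J(t^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The Seifert fibrations of $E$ and $W$ come from circle actions. So $Q$ has a $T^2$-action whose two factors have orbits $s$ and $\lambda+2q\mu$ on the boundary. Likewise $S^1_v\times W$ has a $T^2$-action with orbits $\mu$ and $f$. In $H_1(\partial Q)$ we have
\[s+2(\lambda+2q\mu)=f+(4q-1)\mu.\]
This class defines a circle action on each piece. After isotoping the gluing map to be linear, the two actions fit together.

The action on $Q$ is free, with quotient $E$. It is also free on $S^1_v\times W$, since the only nontrivial isotropy group in $W$ has order two and $4q-1$ is odd. The quotient $Y_0$ of this piece carries the residual action of $S^1_v$. It is Seifert fibered over an annulus, with regular fiber $\mu$ and one exceptional fiber of order two. Put $Y=N/S^1=E\cup Y_0$.

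The classes $\mu,w,f$ form a basis of $H_1(\partial N)$, so $\mu,w$ form a basis of $H_1(\partial Y)$. Since $f=2\lambda+2w$ in $H_1(W)$, we have
\[H_1(Y_0)=\langle\mu,\lambda,w\mid 2\lambda+2w+(4q-1)\mu=0\rangle,\]
and $H_1(Y)$ is the quotient by $\lambda$. This proves (1). It also gives $H^2(Y)=H_1(Y,\partial Y)=0$, so the bundle $N\to Y$ is trivial.

The slope $w$ meets the fiber once, so filling $Y_0$ along $w$ gives a solid torus. By the presentation above its meridian is $2\lambda+(4q-1)\mu$. This slope meets the fiber $\lambda+2q\mu$ of $E$ once, so the filled manifold is a lens space \cite{Mos}. This proves (2).

The Reidemeister torsions of $E$ and $Y_0$ over $\mathbb Q(t)$ are
\[\frac{\Delta_J(t^2)}{t^2-1}\qquad\text{and}\qquad\frac{t^2-1}{t-1}.\]
Their product is the torsion $\Delta_Y(t)/(t-1)$ of $Y$ \cite{Tur}. This proves (3).
\end{proof}

Decorate $Y$ by any spin structure and the character $\psi(n)=i^n$ of $H_1(Y)=\Z$. Then $\psi(\mu)=-1$ and $\psi(w)=i$.

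\begin{lem}\label{lem:knot}
There is a knot $a\subset Y$ with $\psi(a)=\pm i$, and a Dehn surgery on $a$ that turns $Y$ into the exterior of a knot $k\subset S^3$, such that the decoration of $Y\setminus\nu a$ extends over the new solid torus. Moreover
\[|\Delta_k(-1)|=1\qquad\text{and}\qquad|\Delta_k(i)|=q.\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:product}, $Y$ is the exterior of a knot with meridian $w$ in a lens space of odd order. Let $a\subset Y$ be the core of a Heegaard solid torus of this lens space. Passing $a$ through the knot multiplies $\psi(a)$ by $\psi(w)^{\pm1}=\pm i$, so we may arrange that $\psi(a)=\pm i$.

On $\partial\nu a$, let $\gamma_0$ be the meridian of $a$, and let $\kappa$ be the meridian of the complementary solid torus in the lens space. These slopes have odd intersection number, and $\psi(\gamma_0)=1$. Hence $\psi(\kappa)=\pm i$. Choose a slope $\gamma$ meeting $\kappa$ once. After adding a multiple of $\kappa$ to it, we have $\psi(\gamma)=1$.

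Surgery along $\gamma$ turns the lens space into $S^3$, and $Y$ into the exterior of a knot $k$ with meridian $w$. The character $\psi$ extends. The primitive classes $\gamma$ and $\gamma_0$ both lie in the kernel of the nontrivial character $\psi^2$, so they agree modulo two. Hence the spin structure extends too.

Let $\rho$ be $\psi$ or $\psi^2$, and let $\zeta=\rho(w)$, which is $i$ or $-1$ respectively. By Lemma \ref{lem:product}(3), the $\rho$-twisted complex homology of $Y$ vanishes and its torsion has modulus $|\Delta_J(\zeta^2)|/|\zeta-1|$. Gluing in a solid torus divides the torsion by $\rho(\text{core})-1$ \cite{Tur}. The old core is $a$, the new one is parallel to $\kappa$, and $|\rho(a)-1|=|\rho(\kappa)-1|\neq0$. So the surgery preserves the modulus of the torsion, and $|\Delta_k(\zeta)|=|\Delta_J(\zeta^2)|$. Finally, $|\Delta_J(1)|=1$ and $|\Delta_J(-1)|=q$.
\end{proof}

\begin{prop}\label{prop:degree}
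For $J=T(2,q)$, the manifold $M$ of Construction \ref{con:main} has $|\deg(M)|=q$, with either orientation.
\end{prop}

\begin{proof}
Decorate $N=S^1\times Y$ by pulling back $\psi$, and by taking the product spin structure which is translation-invariant on $S^1$. The curve $\sigma$ projects to the slope $\mu+2w$ on $\partial Y$, whose class in $H_1(Y)$ is $4-8q$. So $\psi(\sigma)=1$. As this class is even, the slope agrees modulo two with the null-homologous slope of $Y$, and so $\omega(\sigma)\neq0$. Thus the decoration extends over $M$. It is acyclic because $M$ is a homology $S^1\times S^3$.

Perform the surgery of Lemma \ref{lem:knot}, multiplied by $S^1$, on the torus $S^1\times a\subset M$. By Lemma \ref{lem:reglue} the degree does not change. The result is a decorated filling of $S^1\times(S^3\setminus\nu k)$ by $T^2\times D^2$.

Now replace this filling by the one in which $\partial D^2$ is the sum of the $S^1$ factor and the Seifert longitude of $k$. On this curve $\psi$ is trivial and $\omega$ is nonzero, so the decoration again extends. Since $\psi(w)=i$, Lemma \ref{lem:reglue} applies a second time. For suitable orientations of $S^3$ and $k$, the manifold we have reached is the result of surgery on the 1-roll spin of $k$. The knot $k$ has determinant one, so by (D2) and (D3) the degree is $|\Delta_k(i)|=q$.
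\end{proof}

\subsection{Proofs of the main results}

\mainthm*

\begin{proof}
Let $P_q=P(T(2,q))=K\#P_+$. By Theorem \ref{thm:onemin} it lies in the standard $S^4$ and has $\beta(P_q)=1$. Its group is therefore generated by one meridian, and so is $\Z/2$. By \cite[Theorem A]{COP}, $P_q$ is topologically isotopic to $P_+$.

By Lemma \ref{lem:crosscap}, the group of $P_q$ is the quotient of the group of $K$ by the square of a meridian. Hence the double branched cover of $K$ is simply connected. It has Euler characteristic two, so it is a homotopy sphere. Now (D1), (D2) and Proposition \ref{prop:degree} give
\[|\deg(P_q)|=|\deg(K)|=|\deg(M)|=q.\]
As $|\deg(P_+)|=1$, the surfaces are pairwise distinct.
\end{proof}

\ribboncor*

\begin{proof}
A rotation of $S^4$ turns a position with one minimum into a position with one maximum. Removing a small ball about that maximum leaves a ribbon M\"obius band bounded by the unknot. Capping it with a trivial disk recovers $P_q$, so these bands are pairwise inequivalent. A position with one minimum and one maximum would have three critical points, and $P_q$ would be unknotted by \cite{BS}.
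\end{proof}

\begin{cor}\label{cor:genus}
For each $n\geq1$, the surfaces $P_q\#(\#^{n-1}P_+)$ of nonorientable genus $n$ have bridge number one and are topologically unknotted. They are smoothly knotted and pairwise distinct.
\end{cor}

\begin{proof}
Summing with $P_+$ adds a saddle and no minimum. The double branched cover is a connected sum of $n$ homotopy $\overline{\mathbb{CP}}^2$'s. Each real spin$^c$ structure on it with $c_1^2=-n$ is a connected sum of structures with $c_1^2=-1$. By the connected sum formula for the degree \cite[Section 1.2]{Bar}, all of these have $|\deg|=q$. The unknotted surface with the same genus and normal Euler number is $\#^nP_+$, where they all have $|\deg|=1$.
\end{proof}

\sphereprop*

\begin{proof}
Turning $K$ upside down, write it as the union of a ribbon disk $D$ for the unknot and a trivial disk. The double of $D$ is the connected sum of $K$ with a mirror image $\overline K$. Surgery on this 2-knot gives $\partial(X_D\times I)$, where the exterior $X_D$ of $D$ has handles of index at most two. This manifold is obtained from $S^4$ by surgeries of codimension at least three, so it has a metric of positive scalar curvature \cite{GL}. By (D1), (D2) and (D4), $|\deg(K)|\cdot|\deg(\overline K)|=1$.
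\end{proof}

In particular, a 2-knot with group $\Z$ and degree different from one would have $\mu(K)<\beta(K)$.

\section{Applications to Bridge Trisections}\label{sec:trisections}

A $(b;c_1,c_2,c_3)$-\textbf{bridge trisection} cuts $(S^4,S)$ into three 4-balls containing $c_1$, $c_2$ and $c_3$ trivial disks, which meet in pairs along trivial tangles with $b$ strands \cite{MZ}. The index $b(S)$ is the least possible $b$. We have $b=c_1+c_2+c_3-\chi(S)$, and $\beta(S)$ is the least value taken by any $c_j$ \cite[Section 6]{JP}. Meier and Zupan proved that a connected surface with $b(S)\leq3$ is unknotted \cite{MZ}.

\trithm*

\begin{proof}
The projective planes $P_q$ and the Klein bottles $P_q\#P_+$ are knotted, so they have $b\geq4$. They have $\beta=1$, so $3\beta-\chi$ is $2$ for the former and $3$ for the latter. Both families are infinite by Corollary \ref{cor:genus}.

Let $S$ be the split union of $n$ copies of $P_3$. Each component needs a minimum, so $\beta(S)=n$ and $3\beta(S)-\chi(S)=2n$. A bridge trisection of $S$ restricts to a bridge trisection of each component, so $b(S)\geq4n$.
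\end{proof}

The proof of Proposition \ref{prop:criterion} gives no useful bound on the number of maxima, and the classification in \cite{MZ} is our only source of lower bounds. This leaves two problems.

\begin{quest}
Is there a knotted projective plane with one minimum and two maxima?
\end{quest}

\begin{quest}
Does $b(P_q)$ tend to infinity with $q$? More generally, is $b(S)-3\beta(S)+\chi(S)$ unbounded on connected surfaces?
\end{quest}

\end{document}
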